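\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\def\les{\lesssim}
\def\pa{\partial}
\def\a{\alpha}
\def\om{\omega}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\Lb{\underline{L}}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cC{\mathcal{C}}
\def\cR{\mathcal{R}}
\def\cJ{\mathcal{J}}
\def\cT{\mathcal{T}}
\def\cW{\mathcal{W}}
\def\cG{\mathcal{G}}
\def\cO{\mathcal{O}}
\def\fm{\mathfrak{m}}
\def\fe{\mathfrak{e}}
\def\fp{\mathfrak{p}}
\def\fs{\mathfrak{s}}
\def\one{\mathbf{1}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{Large data scattering for the defocusing Klein-Gordon equation on the line below the mass-critical power}
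\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for $3<p<5$, every real solution of $\phi_{tt}-\phi_{xx}+\phi+|\phi|^{p-1}\phi=0$ whose initial energy density has a finite first moment scatters in the energy space. No smallness, symmetry or additional regularity is assumed. This covers the whole interval between the long range power $p=3$ and the mass-critical power $p=5$, at which the known large data theory stops. Near the light cone we use the weighted flux method of Klainerman, Wang and Yang. Inside the cone we show that the hyperboloidal energy, minus an approximate particle number, decays like the inverse of the hyperbolic time. This serves as a substitute for the pseudo-conformal law of the Schr\"odinger equation.
\end{abstract}

\section{Introduction}

This paper concerns the long time behaviour of large real solutions of the defocusing Klein-Gordon equation on $\R^{1+1}$,
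\begin{equation}\label{KG}\tag{NLKG}
\Box\phi+\phi+f(\phi)=0,\qquad \Box=\pa_t^2-\pa_x^2,\quad f(\phi)=|\phi|^{p-1}\phi .
\end{equation}
Put $F(\phi)=|\phi|^{p+1}/(p+1)$. For data $(\phi,\phi_t)(0)\in H^1\times L^2$ there is a unique global solution, and it conserves the energy
\[
E=\int_\R e(t,x)\,dx,\qquad e=\tfrac12(\phi_t^2+\phi_x^2+\phi^2)+F(\phi).
\]
The solution is said to scatter if it approaches free solutions in $H^1\times L^2$ as $t\to\pm\infty$. In space dimension $n$, free solutions decay like $|t|^{-n/2}$, so that the nonlinearity is of short range precisely when $p>1+2/n$. It is a classical problem to decide whether large localized solutions scatter in this whole range.

\medskip

The large data theory began with Morawetz-Strauss \cite{MS}. For energy-subcritical powers $p>1+4/n$, scattering of all finite energy solutions is due to Brenner \cite{Br} and Ginibre-Velo \cite{GV} when $n\ge3$, and to Nakanishi \cite{Na} when $n=1,2$. The mass-critical power $p=1+4/n$ was reached by concentration compactness, by Killip-Stovall-Visan \cite{KSV} for $n=2$, Ikeda-Inui-Okamoto \cite{IIO} for $n=1$ and Cheng-Guo-Masaki \cite{CGM} for $n\ge3$. On the line these results require $p\ge5$.

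\medskip

For $3<p<5$, all the scattering results that we know of for the Cauchy problem assume small data. We refer to Strauss \cite{St} and, for the full range $p>3$ in weighted Sobolev spaces, to Hayashi-Naumkin \cite{HN}. At $p=3$ even small solutions acquire a logarithmic phase correction, as shown by Delort \cite{De} and Lindblad-Soffer \cite{LS} using the hyperboloidal foliation of Klainerman \cite{Kl}. For the massless equation on the line, large solutions do not scatter but do decay; see Lindblad-Tao \cite{LT} and Wei-Yang \cite{WY}.

\medskip

For the defocusing Schr\"odinger equation the corresponding problem was solved in 1984. Tsutsumi-Yajima \cite{TY} proved scattering in $L^2$ for all short range mass-subcritical powers and all data of finite energy and variance; convergence in $H^1$ is due to Burq-Georgiev-Tzvetkov-Visciglia \cite{BGTV}. Both proofs rest on the pseudo-conformal law, which has no counterpart for \eqref{KG}. The natural candidates are the scaling and conformal multipliers, and these produce a bulk term $\iint\phi^2$ of the wrong sign.

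\medskip

Klainerman-Wang-Yang \cite{KWY} met the same term in their work on the massive Maxwell-Klein-Gordon system, where they used the multiplier $rL$ of Dafermos-Rodnianski \cite{DR}. They observed that outside a light cone the term can be paid for by a second flux, which contains the mass and is available with a weight. Near the cone we use this idea in its original form. Inside the cone $\iint\phi^2$ diverges, and it has to be cancelled exactly. A similar role is then played by the particle number, weighted by the hyperbolic time. A real field does not conserve its particle number, and most of the paper is devoted to estimating the defect.

\subsection{Main results}

We use the null coordinates $u=t-x$, $v=t+x$ and the null frame $L=\pa_t+\pa_x$, $\Lb=\pa_t-\pa_x$. Inside the forward light cone we write
\[
t=\rho\cosh y,\qquad x=\rho\sinh y,
\]
and denote by $\Sigma_\rho$ the hyperboloid on which $\rho$ is constant. The only assumption on the data is the finiteness of
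\[
\E=\int_\R(1+|x|)\,e(0,x)\,dx .
\]

\begin{thm}[Main theorem]\label{main}
Let $3<p<5$ and let $\phi$ be a real solution of \eqref{KG} with $\E<\infty$.
\begin{itemize}
\item[(1)] There is a constant $C$, depending only on $p$ and $\E$, such that
\[
\iint_{\R^{1+1}}|\phi|^{p+1}dxdt+\sup_{\rho\ge1}\int_{\Sigma_\rho}\big(|\pa_y\phi|^2+\rho^2|\phi|^{p+1}\big)dy\le C .
\]
\item[(2)] There is a complex function $A_\infty$, with $\frac12\int|A_\infty|^2\cosh y\,dy=E$, such that
\[
\lim_{\rho\to\infty}\big\|\rho^{1/2}\phi-\Re(e^{i\rho}A_\infty)\big\|_{L^2(\Sigma_\rho,dy)}=0 .
\]
\item[(3)] There are finite energy solutions $\phi^\pm$ of $\Box\phi^\pm+\phi^\pm=0$ such that
\[
\lim_{t\to\pm\infty}\big\|(\phi-\phi^\pm,\ \pa_t\phi-\pa_t\phi^\pm)(t)\big\|_{H^1\times L^2}=0 .
\]
\end{itemize}
\end{thm}

\begin{remark}
Together with \cite{Na,IIO}, the theorem gives scattering for all $p>3$ and all real data with $\E<\infty$. By \cite{De,LS}, the condition $p>3$ cannot be relaxed to $p\ge3$.
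\end{remark}

\begin{remark}
The proof uses that the space dimension is one and that $\phi$ is real. We make no claim about higher dimensions, about data without a weight, or about the sharp pointwise rate $t^{-1/2}$.
\end{remark}

Here is an outline of the argument. Let $\cH(\rho)$ be the energy on $\Sigma_\rho$, measured by the observers $\pa_\rho$, minus the particle number. It consists of the kinetic energy relative to these observers and of the potential energy. If the particle number were conserved, $\rho\cH$ would be essentially decreasing. We know a priori only that $\cH$ is small at some large time. So we must show that, on a stretch $\rho\sim T$ where $\cH\le\Delta$, the particle number changes by $O(\Delta^{1+c})$. There is no upper bound for $T$ in terms of $\Delta$, so this requires space-time estimates that are uniform in $T$.

We obtain them from bilinear virial identities. These are instances of the div-curl principle of Murat and Tartar \cite{Ta}. They appear in dispersive theory in \cite{CGT,PV}; see also \cite{Se} for fluids. We follow Ifrim-Tataru \cite{IT1,IT4} in applying them to frequency localized conservation laws with nonlinear corrections. Those works treat small data and build the corrections from multilinear expansions, which are not available for $|\phi|^{p-1}\phi$. Instead we attach to each point a velocity $V$, for which $(\pa_z+V\pa_s)\phi$ is as small as possible nearby. Here $(s,z)$ are rescaled hyperbolic coordinates. (Fixed velocities are used in a related way in \cite{LT}.) The bilinear identity controls the distance from $\phi$ to a plane wave of velocity $V$. We expand the source terms about this wave and find that the first order terms are divergences.

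The basic bilinear estimate has size $\Delta^{1/2}$, which is too large. Two refinements give the size $\Delta$ for the interactions that can change the particle number: those of two moving waves, and those of a fast wave with the slow background. Once $\cH\les\rho^{-1}$ is known, we conclude by the duality argument of \cite{TY}. The estimates near the cone ensure that no energy is lost at null infinity.

\section{Preliminaries and energy identities}

Throughout, $\a=\frac{p-1}2\in(1,2)$, so that $\frac12\phi f-F=\a F$. Implicit constants may depend on $p$, $\E$ and the cut-off functions, but never on the parameters $T$ and $\Delta$ introduced below. In particular $|\phi|\les1$. Energy identities are justified by the usual approximation. By time reversal it suffices to consider $t\ge0$.

\subsection{The energy flux near the light cone}

Let $\cW=\phi^2+2F(\phi)$. The conservation laws of energy and momentum read
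\begin{equation}\label{null}
\pa_u(L\phi)^2+\pa_v\cW=0,\qquad \pa_v(\Lb\phi)^2+\pa_u\cW=0 .
\end{equation}
Parts (1) and (2) of the next lemma are the one dimensional form of the argument of \cite{KWY}.

\begin{lem}\label{ext}
Let $\ell\ge1$ and $\Omega_\ell=\{t\ge0,\ u\le\ell\}$. The following statements hold, as do their images under $x\mapsto-x$.
\begin{itemize}
\item[(1)] $\iint_{\Omega_\ell}\cW\les_\ell1$.
\item[(2)] $\int(v+\ell)\big((L\phi)^2|dv|+\cW|du|\big)\les_\ell1$ along every spacelike or null curve in $\Omega_\ell$.
\item[(3)] $\int_{-v}^{\ell}\big((\Lb\phi)^2+\cW\big)(u,v)\,du\to0$ as $v\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
The energy flux through an outgoing ray gives $\int\cW(u,v)dv\les\int_{x\ge-u}e(0,x)dx$. Integrating over $u\le\ell$ gives (1). Next,
\[
\pa_u\big((v+\ell)(L\phi)^2\big)+\pa_v\big((v+\ell)\cW\big)=\cW,
\]
and $v+\ell\ge0$ in $\Omega_\ell$. We integrate over the past of the curve and use (1) to obtain (2).

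For (3), the part $u\le-\ell'$ is bounded by the initial energy in $x\ge\ell'$, and the integral of $\cW$ is $O(1/v)$ by (2). So it suffices to show that $g=\chi(u)\pa_u\phi$ tends to zero in $L^2_u$ for each $\chi\in C_c^\infty$. Let $J$ be a bounded interval containing $\supp\chi$. We have $\|\phi\|_{L^2(J)}\les v^{-1/2}$ and $\|\pa_u\phi\|_{L^2(J)}\les1$. Hence $\|\phi\|_{L^\infty(J)}\les v^{-1/4}$ and $\|\chi f\|_{H^1}\les v^{-\a/2}$. Let $P$ be the sharp projection to $u$-frequencies larger than $N$. From $4\pa_vg=-\chi(\phi+f)$ and $g=\pa_u(\chi\phi)-\chi'\phi$ we get
\[
\pa_v\|Pg\|_{L^2}^2\les\|\phi\|^2_{L^2(J)}+N^{-1}v^{-\a/2},\qquad \|(1-P)g\|_{L^2}\les Nv^{-1/2}.
\]
Integrate over $[v_0,v_1]$ with $N=v_1^\sigma$, where $1-\frac\a2<\sigma<\frac12$. This yields
\[
\limsup_{v_1\to\infty}\|g(v_1)\|_{L^2}^2\les\int_{v_0}^\infty\|\phi\|_{L^2(J)}^2dv,
\]
and the right side tends to zero as $v_0\to\infty$ by (1).
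\end{proof}

\subsection{Energy identities on hyperboloids}

We have $\rho\pa_\rho+\pa_y=vL$ and $\rho\pa_\rho-\pa_y=u\Lb$. Lemma \ref{ext}(2) and the conservation of energy therefore bound $(\phi,\phi_\rho)$ in $H^1_y\times L^2_y$ on $\Sigma_1$. The function $\Phi=\rho^{1/2}\phi$ solves
\[
\Phi_{\rho\rho}-\rho^{-2}\Phi_{yy}+\big(1+\tfrac1{4\rho^2}\big)\Phi+\rho^{-\a}f(\Phi)=0 .
\]
Multiplying by $\Phi_\rho$, we find
\begin{equation}\label{hyp}
\sup_{\rho\ge1}\rho\int(\phi_\rho^2+\rho^{-2}\phi_y^2+\phi^2)dy+\int_1^\infty\!\!\int\rho^{-2}\phi_y^2\,dyd\rho\les1 .
\end{equation}

To study the region $\rho\sim T$ we set $s=T\log(\rho/T)$, $z=Ty$ and $\mu=\rho/T=e^{s/T}$. Until Section \ref{improve}, $\Box$ and $\pa$ refer to the coordinates $(s,z)$. The equation becomes
\begin{equation}\label{eq}
\cL\phi:=(\pa_s^2-\pa_z^2+\mu^2)\phi=-\mu^2f(\phi),
\end{equation}
and $(\phi,\phi_s)$ is bounded in $H^1_z\times L^2_z$ when $\mu\sim1$. Write $D=-i\pa_z$, $\om=(\mu^2+D^2)^{1/2}$, and $(\cdot,\cdot)$ for the scalar product in $L^2_z$. A prime on a function of $s$, or on an operator, denotes the $s$-derivative.

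Fix an even smooth function $\pi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $h(\xi)$ be either $\pi(\xi/\Lambda)$ for some $\Lambda\ge1$, or the constant $1$. The symbols
\[
k=\langle\xi\rangle-h,\qquad k^\flat=\xi\pa_\xi k
\]
are both comparable to $\min(\xi^2,|\xi|)$. We evaluate $h,k,k^\flat$ at $D/\mu$ and put
\[
\beta=h\om^{-1},\qquad \gamma=k\om^{-1}=\mu^{-1}-\beta,\qquad
\tilde\phi=\beta\phi_s-\tfrac12\beta'\phi,\qquad \psi=\phi-i\tilde\phi .
\]
Let $c_p$ be the mean value of $F(\cos\theta)$. Our main functional is
\[
\cH=K+U,\qquad K=\tfrac12(\phi_s,\gamma\phi_s)+\tfrac12(\phi,\gamma\om^2\phi),\qquad U=c_p\,\mu\int|\psi|^{p+1}dz .
\]
We define $K^\flat$ like $K$, with $k^\flat$ in place of $k$. By scaling, $K$, $K^\flat$ and $U$ are functions of $\rho$ which do not depend on $T$. For $\mu\sim1$ we have
\[
K\approx K^\flat\approx\|\phi_z\|_{L^2}^2+\|D\langle D\rangle^{-1}\phi_s\|_{L^2}^2 .
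\]
Differentiating $(\phi,\gamma\phi_s)$ gives the virial identity
\begin{equation}\label{vir}
2K=2(\phi,k\om\phi)+(\phi,\gamma\phi_s)'-(\phi,\gamma'\phi_s)+\mu^2(f,\gamma\phi),
\end{equation}
and likewise for $K^\flat$. On the frequencies where $h=1$ we have $\tilde\phi=\om^{-3/2}(\om^{1/2}\phi)_s$, and a direct computation gives there
\begin{equation}\label{psi}
\psi_s=\Big(i\om-\frac{\om'}{2\om}\Big)\psi+i\mu^2\om^{-1}f-i\om^{-1/2}\big(\om^{-1}(\om^{1/2})'\big)'\phi .
\end{equation}
The last multiplier is $O(T^{-2})$.

\begin{lem}\label{heat}
Let $\mu\sim1$.
\begin{itemize}
\item[(1)] We have $\|\psi\|_{L^\infty}\les\cH^{\frac2{p+3}}$, $\|\psi_s-i\mu\psi\|_{L^2}\les\cH^{\frac12}+T^{-1}$ and $|K'|+|U'|\les(\cH+T^{-1})^{\frac43}$.
\item[(2)] The function $\cH_0=K-\frac12(\phi,\gamma'\phi_s)+\frac14(\phi,\gamma''\phi)+\mu\int F\,dz$ satisfies
\begin{equation}\label{H0}
\cH_0'=-\frac{\mu'}\mu\Big((\phi,k^\flat\om\phi)+\a\mu\int F\,dz\Big)+\mu^2(f,\tilde\phi)+\tfrac14(\phi,\gamma'''\phi).
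\end{equation}
\item[(3)] We have $\int_1^\infty K\,\frac{d\rho}\rho\les1$ and $U\les K^{\frac{p-1}4}$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\|\psi_z\|_{L^2}^2\les K$ and $\|\psi\|_{L^\infty}^{p+3}\les\|\psi_z\|_{L^2}^2\|\psi\|_{L^{p+1}}^{p+1}$, which gives the first bound. The second follows from \eqref{eq}, since $1-\mu\beta$ and $h\om-\mu$ vanish at $\xi=0$. As $p>3$, we obtain
\begin{equation}\label{pow}
\|\psi\|_{L^\infty}^{p-1}\les\cH^{2/3},\qquad \||\psi|^p\|_{L^2}\les\cH^{5/6}.
\end{equation}
This bounds $U'$. Also $|K'|\les K/T+|(f,\gamma\phi_s)|\les K/T+\|f_z\|_{L^2}K^{1/2}$, which proves (1).

The derivative of the quadratic part of $\cH_0$ is
\[
\big(\phi,\om(\gamma\om)'\phi\big)+\tfrac14(\phi,\gamma'''\phi)-\mu^2\big(f,\gamma\phi_s-\tfrac12\gamma'\phi\big).
\]
Here $(\gamma\om)'=-\frac{\mu'}\mu k^\flat$ and $\gamma\phi_s-\frac12\gamma'\phi=\frac{\phi_s}\mu+\frac{\mu'\phi}{2\mu^2}-\tilde\phi$. This gives (2), for any positive function $\mu(s)$.

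For (3), integrate \eqref{vir} over each dyadic interval of $\rho$, and use $|(f,\gamma\phi)|\les\|\phi_z\|_{L^2}^2$ and \eqref{hyp}. The bound for $U$ is the Gagliardo-Nirenberg inequality.
\end{proof}

\subsection{Local norms}\label{local}

In the rest of this section, $\mu:\R\to[0.99,1.02]$ is any smooth function with $|\mu^{(j)}|\les T^{-j}$. Points of the $(s,z)$ plane are denoted by $X,Y$, and the dual variables by $(\tau,\xi)$. Multipliers have smooth symbols, bounded with all their derivatives. A spatial multiplier depends only on $\xi$.

We use two averages. Let $\chi_1\ge0$ be a Schwartz function on $\R^2$ with integral one and spectrum in the unit ball. The \emph{fast average} is
\[
\av{g}=\chi*g,\qquad \chi=r^2\chi_1(r\,\cdot),
\]
where $r>0$ is small compared with all frequency gaps that occur below. Thus $\av{gg_*}$ only involves frequencies of $g$ and $g_*$ that are opposite up to $r$. The \emph{slow average} is
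\[
[g]=\varpi*g,\qquad \varpi=R^{-2}\varpi_1(\cdot/R),\qquad \varpi_1=c\,\chi_1*\langle\cdot\rangle^{-100},\qquad \int\varpi_1=1,
\]
where $R$ is a large constant. The weight $\varpi$ is positive and has spectrum in the ball of radius $1/R$. It satisfies $|\pa^j\varpi|\le C_jR^{-j}\varpi$ and $\varpi*\varpi\approx\varpi$. The weight $\varpi*\chi$ has the same properties and is comparable to $\varpi$, so it can be used in place of $\varpi$. The local norms
\[
\|g\|=[|g|^2]^{1/2},\qquad \|g\|_1=\|g\|+\|\pa g\|
\]
are functions of $X$. Multipliers are bounded for $\|\cdot\|$. The bound for $m(D/\la)$ is independent of $\la$ and $R$ if $\la R\ge1$.

Given $X$, we write $g=\cO(B)$ if $\|\langle\cdot-X\rangle^{-n}g\|_{L^2(\R^2)}\les B$ for some fixed $n$. We write $g=\cO_\infty(B)$ if the same holds in $L^\infty$. We shall use the following elementary facts freely.
\begin{itemize}
\item Multipliers preserve $\cO(B)$. If $g=\cO(B)$ and $g_*=\cO(B_*)$, then $|\av{gg_*}(X)|\les BB_*$.
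\item If $g$ has bounded $\xi$-spectrum and $g,g_s=\cO(B)$, then $g=\cO_\infty(B)$.
\item If $g=\cO(\|g_*\|)$ uniformly at every point, then $\|g\|\les\|g_*\|$.
\item $\mu-\mu(X)=\cO_\infty(1/T)$. We denote by $\cL_X$ the operator $\cL$ with $\mu$ frozen at $X$.
\end{itemize}
Multipliers can be transposed at the cost of a divergence. If $N$ is convolution with the kernel $N(Y)$, then
\begin{equation}\label{transp}
Ng\cdot g_*-g\cdot N^tg_*=-\dv\int\!\!\int_0^1Y\,N(Y)\,g(X-Y+\theta Y)\,g_*(X+\theta Y)\,d\theta dY .
\end{equation}

For a real function $g$ put
\[
Q=[\mu^2g^2],\qquad Z=\tfrac14\Box\|g\|^2,\qquad Z_1=-\tfrac12[g\cL g].
\]
Then $|Z|\le CR^{-2}\|g\|^2$, and expanding $\Box g^2$ gives
\begin{equation}\label{locvir}
\|g_s\|^2-\|g_z\|^2=Q+2Z+2Z_1 .
\end{equation}
Let $W_\kappa=\pa_z+\kappa\pa_s$. The \emph{speeds} of a spatial symbol $m$ are the numbers $|\xi|(\mu^2+\xi^2)^{-1/2}$ with $\xi\in\supp m$ and $\mu\in[0.99,1.02]$.

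\begin{lem}\label{lin}
Let $g$ be real and $|\kappa|\le1$.
\begin{itemize}
\item[(1)] If $|\kappa|$ stays at a fixed distance from the speeds of $m$, then
\[
\|m(D)g\|_1\les\|W_\kappa g\|+\|\cL g\|+T^{-1}\|g\| .
\]
\item[(2)] If $|\kappa|\le v_0<1$ and $W_\kappa g,\ \cL_Xg=\cO(B)$, then there is a plane wave
\[
g^\circ=A\cos\big(\om_0(s-\kappa z)+\theta_0\big),\qquad \om_0=\mu(X)(1-\kappa^2)^{-1/2},
\]
such that $g-g^\circ$ and $\pa(g-g^\circ)$ are $\cO(B)$.
\end{itemize}
\end{lem}

\begin{proof}
For $\xi$ near $\supp m$, the hypothesis of (1) gives
\[
\frac{|\xi+\kappa\tau|}{\langle\tau,\xi\rangle}+\frac{|\mu^2+\xi^2-\tau^2|}{\langle\tau,\xi\rangle^2}\gtrsim1 .
\]
Define, with $c$ small,
\begin{equation}\label{part}
\Pi_2=\pi\Big(\frac{\xi+\kappa\tau}{c\langle\tau,\xi\rangle}\Big),\qquad \Pi_1=1-\Pi_2 .
\end{equation}
For such $\xi$, the operator $W_\kappa$ is elliptic near $\supp\Pi_1$, and $\cL_X$ is elliptic near $\supp\Pi_2$. So $m(D)g$ and its gradient are $\cO$ of the right side in (1) at every point. This proves (1).

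For (2), a Lorentz boost reduces us to $\kappa=0$. Let $\bar g(s)$ be the average of $g$ in $z$ against a bump function centred at $X$. Then $g-\bar g=\cO(B)$ and $\bar g''+\mu(X)^2\bar g=\cO(B)$. Solving this equation gives $g^\circ$ with $g-g^\circ=\cO(B)$. To bound the $s$-derivative, multiply $\cL_X(g-g^\circ)=\cO(B)$ by $\langle\cdot-X\rangle^{-2n}(g-g^\circ)$ and integrate by parts.
\end{proof}

\subsection{Bilinear identities}

Let $I$ be an interval of length at most $T$, and let $\zeta(s)=(1+\dist(s,I)/R)^{-20}$. For two currents write $J\wedge J_*=J^0J_*^1-J^1J_*^0$. Differentiating $\zeta\iint_{z<z'}J^0(s,z)J_*^0(s,z')dzdz'$ gives the div-curl inequality
\begin{equation}\label{divcurl}
\Big|\iint\zeta\,J\wedge J_*\Big|\le\int\Big(|\zeta'|\,\|J^0\|_{L^1}\|J_*^0\|_{L^1}+\zeta\|\dv J\|_{L^1}\|J_*^0\|_{L^1}+\zeta\|J^0\|_{L^1}\|\dv J_*\|_{L^1}\Big)ds,
\end{equation}
where the norms are taken in $z$. For real $g$, the densities
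\[
\fe=\tfrac12(g_s^2+g_z^2+\mu^2g^2),\qquad \fp=-g_sg_z,\qquad \fs=\tfrac12(g_s^2+g_z^2-\mu^2g^2)
\]
satisfy
\begin{equation}\label{cons}
\dv(\fe,\fp)=g_s\cL g+\mu\mu'g^2,\qquad \dv(\fp,\fs)=-g_z\cL g .
\end{equation}
By \eqref{locvir},
\begin{equation}\label{es}
[\fe]=\|g_s\|^2-(Z+Z_1),\qquad [\fs]=\|g_z\|^2+(Z+Z_1).
\end{equation}
Let $\fm(g)^2=\|g_s\|^2\|g_z\|^2-[g_sg_z]^2$. For any function $F_1$ we then have
\begin{equation}\label{wedge}
([\fe]+F_1)([\fs]-F_1)-[\fp]^2=\fm(g)^2+(Z+Z_1)^2+QZ+Q(Z_1-F_1)-F_1^2 .
\end{equation}
The term $QZ$ has no sign. The next lemma shows that it can be absorbed. We write $\pa_\pm=\pa_s\pm\pa_z$, $g_\pm=\pa_\pm g$ and $\Gamma(g)=\|g_+\|\|g_-\|$.

\begin{lem}\label{garding}
Let $R$ exceed an absolute constant, and let $g$ be real with $\sup_s\|(g,\pa g)(s)\|_{L^2}\les1$. Then
\begin{align*}
\iint\zeta\big(\fm^2+\tfrac12Z^2+QZ\big)\ge{}&\tfrac12\iint\zeta\,\fm^2-C\iint\zeta\,(\Gamma+\|g\|^2)\|\cL g\|^2\\
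&-C\int\Big(|\zeta'|+\frac\zeta T\Big)\sup_z\|g\|^2ds .
\end{align*}
\end{lem}

\begin{proof}
The difference $4Z-\mu^{-2}\Box Q$ is $O(1/T)$ in $L^1_z$. Hence, up to the last error term,
\[
\iint\zeta\,QZ=-\tfrac14\iint\zeta\mu^{-2}\pa_+Q\,\pa_-Q .
\]
Fix a point. By symmetry we may suppose that $\kappa=\|g_+\|/\|g_-\|\le1$ there, and we treat $\kappa$ as a constant. We combine
\[
\pa_-(g_+^2)+\pa_+(\mu^2g^2)=2g_+\cL g+2\mu\mu'g^2
\]
with \eqref{locvir}, that is, with $A_0:=[g_+g_-]=Q+2Z+2Z_1$. This gives $(\pa_++\kappa\pa_-)Q=\Theta+O(\|g\|^2/T)$, where
\[
\Theta=-(\pa_-\varpi)*\big(g_+(g_+-\kappa g_-)\big)-2\kappa\pa_-(Z+Z_1)+2[g_+\cL g].
\]
Completing the square, we find $\pa_+Q\,\pa_-Q\le\Theta^2/(4\kappa)+C\|g\|^4/T$. (If $\kappa=0$, then $\Theta=0$ and the first term is absent.) Now $\|g_+\|^2=\kappa\Gamma$ and $\|g_+-\kappa g_-\|^2=2\kappa(\Gamma-A_0)$. Thus, with an absolute constant,
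\[
\Theta^2/\kappa\le C\big(R^{-2}\Gamma(\Gamma-A_0)+|\pa Z|^2+(\Gamma+\|g\|^2)\|\cL g\|^2\big).
\]
Since $\Gamma^2-A_0^2=4\fm^2$ and $Q\ge0$, we have
\[
\Gamma(\Gamma-A_0)\le8\fm^2+2\min(A_0,0)^2\le8\fm^2+8(Z+Z_1)^2 .
\]
Finally $\iint\zeta|\pa Z|^2\le CR^{-2}\iint\zeta Z^2$, because $Z$ has spectrum in the ball of radius $1/R$ and $\zeta$ varies on the scale $R$. The lemma follows for large $R$.
\end{proof}

\section{Proof of main theorem}

\subsection{Bootstrap argument}\label{boot}

Let $T\le T_1\le e^{1/100}T$. We make the bootstrap assumption
\begin{equation}\label{BA}
\cH(\rho)\le\Delta\quad\text{for }T\le\rho\le T_1,\qquad\text{where }T^{-1}\le\Delta\le\Delta_0 .
\end{equation}
The constant $\Delta_0$ is small, depending on $p$, $\E$ and $h$. Our goal is the following proposition.

\begin{prop}\label{key}
Let $c_*=\min\big(\frac{2(p-3)}{p+3},\frac16\big)$. If \eqref{BA} holds and $h$ has compact support, then
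\[
\Big|\cH(T_1)-\cH(T)+\int_T^{T_1}(K^\flat+\a U)\frac{d\rho}\rho\Big|\les\Delta^{1+c_*}.
\]
If $h\equiv1$, the same holds with the right side $\Delta^{1+c_*}+T\Delta^{1+\a}$.
\end{prop}

The proof occupies Sections \ref{boot}--\ref{number}. We first fix the parameters. Put
\[
\ep=\Delta^{\frac{2(p-3)}{p+3}},\qquad \la_0=\tfrac1{40},\qquad \la_{j+1}=c_0\la_j^2,
\]
where $c_0$ is a small absolute constant. Choose an integer $n_*\ge\frac{p+3}{4(p-3)}$, so that $\ep^{n_*}\le\Delta^{1/2}$. Only the $\la_j$ with $j\le2n_*+2$ will be used. We take $R$ large enough for Lemma \ref{garding}, and with $\la_jR\ge1$ for these $j$. We write $g_{\le j}=\pi(D/\la_j)g$ and $g_{>j}=g-g_{\le j}$.

Let $I\subset[0,T/100]$ be the $s$-interval corresponding to $[T,T_1]$. We keep $\mu=e^{s/T}$ on $[-T/200,3T/200]$ and extend it as a smooth function of $s/T$ with values in $[0.99,1.02]$, constant near $\pm\infty$. We continue $\phi$ as a solution of \eqref{eq}. Its energy is then bounded for all $s\in\R$. We may assume $\phi\not\equiv0$.

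Define the following functions of $X$:
\begin{gather*}
b=\|\phi\|_1,\qquad a=\|\phi_z\|,\qquad b_j=\|\phi_{>j}\|_1,\qquad q=\|\phi\|^2,\qquad G=[|\phi|^{p+1}],\\
V=-\frac{[\phi_s\phi_z]}{\|\phi_s\|^2},\qquad \delta=\min_\kappa\|W_\kappa\phi\|,\qquad \cD=b^2\delta^2+qG+\frac{b^4}{T^2},\qquad d=\frac{\cD^{1/2}}b .
\end{gather*}
The minimum is attained at $\kappa=V$, and we write $W=W_{V(X)}$. Note that $\delta+b/T\les d\les b$. By \eqref{locvir}, $q/2\le\|\phi_s\|^2-a^2\les q$. Hence $|V|<1$, $\|\phi_s\|\approx b$ with absolute constants, and $\fm(\phi)\approx b\delta$. Moreover
\begin{equation}\label{V}
\|W_\kappa\phi\|^2=\delta^2+(\kappa-V)^2\|\phi_s\|^2,\qquad (1-V^2)b^2\les q+\delta^2,\qquad |\pa V|\les\delta/b .
\end{equation}
The last bound follows from $\|\phi_s\|^2\pa V=-(\pa\varpi)*(\phi_sW\phi)$. Averaging the first identity with $\kappa=V(X)$ gives
\begin{equation}\label{osc}
\big[\delta^2+b^2|V-V(X)|^2\big](X)\les\delta(X)^2 .
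\end{equation}
The local energy inequality shows that $\phi,\psi=\cO_\infty(b)$. By \eqref{V} and Jensen's inequality,
\begin{equation}\label{bdd}
b^{p+3}+b^2G\les\cD\qquad\text{if }|V|\le v_0<1 .
\end{equation}
At such points $\cL_X\phi=\cO(b^p+b/T)=\cO(d)$. So Lemma \ref{lin}(2) gives a plane wave $\phi^\circ$ of velocity $V$ and amplitude $O(b)$ with
\begin{equation}\label{pw}
\phi-\phi^\circ,\ \pa(\phi-\phi^\circ)=\cO(d).
\end{equation}

Let $I_n=\{s:\dist(s,I)\le n\Delta^{-1/4}\}$. By Lemma \ref{heat}(1), $\cH\les\Delta$ on $I_3$. Since $b^2\les q+a^2$ and $3<p<5$, for $s\in I_2$ we have
\begin{equation}\label{small}
b^{p-3}\les\ep,\qquad b^{p-1}+b^{2p-4}\les\Delta^{2/3},\qquad b^2+a\les\Delta^{1/2},\qquad \int(a^2+b^{p+1})dz\les\Delta .
\end{equation}
For other $s$ we only have $b\les1$ and $\int b^2dz\les1$. \emph{We nevertheless use \eqref{small} as if it held for all $s$.} This changes each integral against $\zeta$ below by $O(\Delta^4)$. Indeed $\int_{\R\setminus I_1}\zeta\les\Delta^4$. For $s\in I_1$, times outside $I_2$ enter only through slow averages. They alter the integrands, all of which are at least quadratic in the local norms, by $O(b\,\mathfrak t)$, where $\mathfrak t^2=[b^2\one_{\R\setminus I_2}]$. Finally,
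\[
\int_{I_1}\int b\,\mathfrak t\,dzds\les\int_{I_1}\dist(s,\R\setminus I_2)^{-49}ds\les\Delta^4 .
\]
With this convention, $\|f\|^2\les\Delta^{2/3}G$ and $G\les\Delta^{2/3}q$.

\subsection{Structure of the source terms}

The estimates of this subsection are pointwise in $X$. Put
\[
\cR=\ep\cD+b^{p+1}/T .
\]
Then $b^{p-1}d^2\les\cR$, and $b^{2p}\les\cR$ if $|V|\le v_0<1$. Freezing $\mu$ at $X$ in the fast average of an expression of degree $p+1$ costs $O(b^{p+1}/T)$.

\begin{lem}\label{direct}
Let $m_1,m_2$ be spatial multipliers, and let $g$ be $m_2\phi$ or one of its first derivatives. Suppose that $|V|$ stays at a fixed distance from the speeds of one of the two symbols. If $|V|>1/2$, suppose also that this symbol has compact support. Then $|\av{m_1f\cdot g}|\les\cR$.
\end{lem}

\begin{proof}
We may localize both factors near the support of that symbol. We split $g$ by \eqref{part} with $\kappa=V$, and insert slightly larger cut-offs $\tilde\Pi_i$ on $f$. In the first piece we invert $W$ on both factors. Since $Wf=f'(\phi)W\phi$, it contributes $O(b^{p-1}\delta^2)$.

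In the second piece we invert $\cL_X$ on $g$. If the localized $\tilde\Pi_2f$ is $\cO(B)$, the contribution is $O(B^2+b^{p+1}/T)$. For $|V|\le1/2$ we take $B=b^p$. For $|V|>1/2$ the localization is compact in $(\tau,\xi)$. We can then take $B=\int\langle Y-X\rangle^{-n}|\phi|^pdY$ with $n$ large, and $B^2\les b^{p-3}qG$ by the Cauchy-Schwarz inequality.
\end{proof}

Without the separation of speeds, the same bound holds modulo a divergence. For a spatial multiplier $m$ that preserves real functions and a constant vector $\nu$, put
\[
\sigma_\nu=\mu^2\,mf\cdot(\nu\cdot\pa)m\phi,\qquad F_m=\mu^2\big|m\big(\mu V(1-V^2)^{-1/2}\big)\big|^2\av{F(\phi)} .
\]
Up to sign, $\sigma_{\pa_s}$ and $\sigma_{\pa_z}$ are the nonlinear sources in \eqref{cons} for $g=m\phi$.

\begin{lem}\label{corr}
Suppose that $m(\xi)$ equals $0$ for all large $|\xi|$, or equals $1$ for all large $|\xi|$. Let $\vartheta$ be smooth on $[-1,1]$ and constant near each of $\pm1$.
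\begin{itemize}
\item[(1)] There is a current $\cC_\nu$, linear in $\nu$, such that
\[
\vartheta(V)\av{\sigma_\nu}=\dv\cC_\nu+O(\cR),\qquad |\cC_\nu|\les b^{p-1}(q+\delta^2).
\]
The current and the error vanish where $V\notin\supp\vartheta$. The same statement holds for the source $\mu^2f\tilde\phi$ if $h$ has compact support.
\item[(2)] If $\vartheta\equiv1$, then $\cC_\nu=F_m\nu+\tilde\cC_\nu$. Here $\tilde\cC_\nu=O(b^{p+1})$ is supported in $\{|V|\le v_0\}$ for some $v_0<1$, and
\begin{equation}\label{diag}
\tilde\cC^1_W-V\tilde\cC^0_W=O(b^pd).
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
For $|V|$ close to $1$, Lemma \ref{direct} gives
\[
\av{\sigma_\nu}=\dv\big(m(\infty)\mu^2\av{F}\nu\big)+O(\cR),
\]
and $\av{F}\les b^{p-1}q$. We next consider $|V|\le v_0<1$.

\emph{Step 1: expansion about the plane wave.} By \eqref{transp}, $\sigma_\nu/\mu^2$ is the sum of $f\cdot(\nu\cdot\pa)|m|^2\phi$ and the divergence of a bilinear expression in $f$ and $(\nu\cdot\pa)m\phi$. The symbols of $W$ and $\cL_X$ vanish together only at $\pm\om_0(1,-V)$, and near these points they form a system of coordinates. There is a unique real vector $c$ such that $(\nu\cdot\pa)|m|^2-c\cdot\pa$ has a symbol vanishing to second order along the mass shell at one of these points. The symbol is odd, so it does the same at the other. By Taylor's formula and a partition of unity,
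\[
(\nu\cdot\pa)|m|^2=c\cdot\pa+N_1W^2+N_2\cL_X ,
\]
where $c$ and the multipliers $N_1,N_2$ are linear in $\nu$ and smooth in $(V,\mu)$. Therefore
\[
\av{f\cdot(\nu\cdot\pa)|m|^2\phi}=c\cdot\pa\av{F}+W\av{f\,N_1W\phi}-\av{Wf\cdot N_1W\phi}+\av{f\,N_2\cL_X\phi}.
\]
The last two terms are $O(\cR)$. The first two form a divergence as long as $(V,\mu)$ is frozen. Letting $\mu$ vary costs $O(\cR)$. Letting $V$ vary produces $\pa V$, multiplied by fast averages of degree $p+1$ in $\phi$. Moving a function of $V$ inside the divergence produces terms of the same kind.

Put $n=\av{\fe+\mu^2F}$, where $g=\phi$. On $\phi^\circ$ a fast average equals the mean over a period. By \eqref{pw}, each of the coefficients of $\pa V$ is thus a smooth function of $(V,\mu)$ times $n^{\a+1}$, up to $O(b^pd)$. Since $|\pa V|\les d/b$, it remains to treat
\begin{equation}\label{first}
n^{\a+1}\big(\gamma_1\,(V_s+VV_z)+\gamma_2V_z\big),
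\end{equation}
where $\gamma_i(V,\mu)$ are smooth and supported where $V\in\supp\vartheta\cap[-v_0,v_0]$.

\emph{Step 2: the fluid equations.} By \eqref{pw} and \eqref{bdd},
\[
r_1=\av{\fp}-Vn,\qquad r_2=\av{\fs-\mu^2F}-V^2n,\qquad \pa n
\]
are all $O(bd)$. The conservation laws for $\phi$ become
\begin{align*}
n_s+(Vn)_z&=-\pa_zr_1+O(b^2/T),\\
n(V_s+VV_z)&=-\pa_sr_1+V\pa_zr_1-\pa_zr_2+O(b^2/T).
\end{align*}
Since $\a>1$, for any smooth $\gamma_3(V,\mu)$ we have
\[
\gamma_3n^\a\pa r_i=\pa(\gamma_3n^\a r_i)+O(\cR),\qquad \gamma_3n^\a r_i=O(b^pd).
\]
Hence any term $\gamma_3n^{\a+1}(V_s+VV_z)$ is, up to $O(\cR)$, the divergence of a current of size $O(b^pd)$. Modulo terms of these types, the first equation gives
\[
\dv\big(\gamma_2n^{\a+1}(1,V)\big)\equiv-\a\,\gamma_2n^{\a+1}V_z .
\]
This disposes of \eqref{first}, and (1) follows by a partition of unity in $V$. For $\mu^2f\tilde\phi$ we use the same argument with $\nu=\pa_s$ and with $\beta$ in place of $|m|^2$.

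For (2), take $\nu=W$ at the point considered. Then $c=|m(\om_0V)|^2W$, which accounts for $F_mW$. The current given by \eqref{transp} is $O(b^p\delta)$, as is $\av{fN_1W\phi}$. The currents of Step 2 are $O(b^pd)$ or parallel to $(1,V)$. This proves \eqref{diag}.
\end{proof}

The next lemma measures how strongly the low frequencies force the high ones. Put
\[
\cT_j=\cD^{1/2}\|\pa_z\phi_{\le j+1}\|\,b_j+b^2b_{j+1}^2+b^2\cD+V^4qG .
\]

\begin{lem}\label{tail}
Let $\Psi\in C^2(\mathbb C)$ be positively homogeneous of degree $p$. Let $m_1,m_2$ be spatial multipliers, and let $g$ be $m_2\phi_{>j}$ or one of its first derivatives. If $|V|\le\la_j/8$, then
\[
|\av{m_1\Psi(\psi_{\le j+1})\cdot g}|\les\ep\cT_j+b^pb_j/T .
\]
\end{lem}

\begin{proof}
Write $\eta=\psi_{\le j+1}$. Apply \eqref{locvir} and \eqref{eq} to $\pa_z\phi_{\le j+1}$, using $\|f_z\|\les a$. This gives $\eta_z=\cO_\infty(a)$. From \eqref{pw} and \eqref{eq} we get $W\eta=\cO(d)$.

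We may insert on $\Psi(\eta)$ a cut-off $P$ to $|\xi|\ge\la_j/2$. In the product $P(\Psi'(\eta)\pa\eta)$, only the frequencies $|\xi|\ge\la_j/4$ of $\Psi'(\eta)$ contribute. On these we can invert $\pa_z$. Hence
\[
PW\Psi(\eta)=\cO(b^{p-2}ad),\qquad P\Psi(\eta)=\cO(b^{p-2}a^2).
\]
Split $g$ by \eqref{part} with $\kappa=V$. In the first piece we invert $W$ on $P\Psi(\eta)$, which gives $O(b^{p-2}ad\,b_j)$. For the second piece, use $f(\phi)=f(\Re\eta)+\cO(b^{p-1}b_{j+1})$ to get
\[
\cL_X\phi_{>j}=\cO\big(b^{p-2}a^2+b^{p-1}b_{j+1}+b_j/T\big).
\]
So that piece contributes $O(b^{2p-4}a^4+b^{2p-2}b_{j+1}^2+b^pb_j/T)$. To finish, note that $a\le\|\pa_z\phi_{\le j+1}\|+b_{j+1}$. Also $a\les\delta+|V|b$ and $b^{p+3}\les qG+b^{p+1}\delta^2$, which give $b^{2p-4}a^4\les\ep(b^2\cD+V^4qG)$.
\end{proof}

\subsection{Bilinear estimates}

\begin{prop}\label{B0}
We have $\iint\zeta\cD\les\Delta^{1/2}$.
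\end{prop}

\begin{proof}
Take $g=\phi$, $F_1=[\mu^2F]$, $J=([\fe]+F_1,[\fp])$ and $J_*=([\fp],[\fs]-F_1)$. Then $\dv J_*=0$. The $L^1_z$ norms of $J^0$, $\dv J$ and $J_*^0$ are $O(1)$, $O(1/T)$ and $O(\Delta^{1/2})$ respectively. So \eqref{divcurl} bounds $\iint\zeta J\wedge J_*$ by $C\Delta^{1/2}$.

In \eqref{wedge} we have $Q(Z_1-F_1)=\a QF_1\gtrsim qG$ and $Z_1^2+F_1^2\les q\|f\|^2$. By \eqref{locvir}, $\Gamma(\phi)\les\fm(\phi)+q$. Thus
\begin{equation}\label{Gf}
(\Gamma(\phi)+q)\|f\|^2\les\Delta^{2/3}\cD .
\end{equation}
Lemma \ref{garding} and \eqref{small} now give $\iint\zeta\cD\les\Delta^{1/2}+\Delta^{2/3}\iint\zeta\cD$. The integral is finite, so the last term can be absorbed.
\end{proof}

We call a function $B$ \emph{acceptable} if $\iint\zeta|B|\les\Delta$. Since $\iint\zeta[\cD]\les\iint\zeta\cD$, the functions
\[
(\Delta^{1/2}+a+b^2)(\cD+[\cD]),\qquad b^4/T^2,\qquad b^{p+1}/T
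\]
are acceptable.

Fix a spatial symbol $M$ with $M(-\xi)=\overline{M(\xi)}$. We require that $M=i\xi$ near $0$, that $M=1$ for $|\xi|\ge1$, and that $M$ vanish only at $0$. Put $w=M(D)\phi$. Then $\|w\|+\|w_z\|\approx a$ and $\|\cL w\|\les\|f_z\|\les\Delta^{2/3}a$. By \eqref{locvir},
\begin{equation}\label{wa}
b_j\les\|w\|_1\approx\|\pa w\|\approx a .
\end{equation}
Let $\delta_w$ be the minimum of $\|\nu\cdot\pa w\|$ over Euclidean unit vectors $\nu$. Then $\fm(w)\approx a\delta_w$.

\begin{prop}\label{B1}
The function $a^2\delta_w^2+V^4qG$ is acceptable.
\end{prop}

\begin{proof}
Take $g=w$, and apply Lemma \ref{corr} with $m=M$ and $\vartheta\equiv1$. Define
\[
J=\big[\av{(\fe,\fp)}+\cC_{\pa_s}\big],\qquad J_*=\big[\av{(\fp,\fs)}-\cC_{\pa_z}\big].
\]
The densities are $O(\Delta)$ in $L^1_z$, and the divergences are $O([\cR]+a^2/T)$. So $|\iint\zeta J\wedge J_*|\les\Delta$. If we omit the $\tilde\cC_\nu$, then $J\wedge J_*$ is given by \eqref{wedge}, with the weight $\varpi*\chi$ and with $F_1=[F_M]$.

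Let $\one_0$ be the indicator function of $\{|V|\le v_0\}$. We claim that
\begin{equation}\label{mix}
[\one_0b^{p+1}]\les b[\cD]^{1/2},\qquad b\big[\one_0b^p\big(d+b|V-V(X)|\big)\big]\les\cD^{1/2}[\cD]^{1/2}.
\end{equation}
This follows from the Cauchy-Schwarz inequality, \eqref{bdd} and \eqref{osc}, once we know that $b^2[\one_0d^2]\les\cD$. If $|V(X)|\le\frac{1+v_0}2$, the latter follows from $[d^2]\les\delta^2+G+b^2/T^2$ and \eqref{bdd}. Otherwise $[\one_0d^2]\les[\one_0b^2]\les\delta^2$ by \eqref{osc}.

Consider the terms of $J\wedge J_*$ that contain $\tilde\cC$. By \eqref{es}, they consist of a term bounded by $C(|Z+Z_1|+F_1+[|\tilde\cC|])[|\tilde\cC|]$, and of the slow average in $Y$ and $Y'$ of
\[
-w_s^2(Y)\,\tilde\cC^1_{\pa_z}(Y')+w_z^2(Y)\,\tilde\cC^0_{\pa_s}(Y')-(w_sw_z)(Y)\,\big(\tilde\cC^0_{\pa_z}-\tilde\cC^1_{\pa_s}\big)(Y').
\]
If $w_z(Y)=-V(Y')w_s(Y)$, this expression equals $-w_s^2(Y)$ times the left side of \eqref{diag} at $Y'$. In general it is therefore bounded by a constant times
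\[
|\pa w(Y)|^2(\one_0b^pd)(Y')+|\pa w(Y)|\big(|Ww(Y)|+|V(Y')-V(X)||\pa w(Y)|\big)(\one_0b^{p+1})(Y').
\]
Since $\|Ww\|\les\delta$, \eqref{mix} shows that the average is $O(a\cD^{1/2}[\cD]^{1/2})$, which is acceptable. Also $[|\tilde\cC|]^2\les b^2[\cD]$, $Z_1^2+F_1^2\les q\|f\|^2$ and $\Gamma(w)\les\Gamma(\phi)$. By \eqref{Gf} and Lemma \ref{garding},
\[
\iint\zeta\big(\tfrac12\fm(w)^2+Q(Z_1-F_1)\big)\le C\Delta .
\]

Next, we have
\[
\tfrac12\av{\mu^2w\,Mf}-F_M=\a F_M+O(\one_0b^pd+\cR).
\]
For $|V|\le v_0$ this follows from \eqref{pw}. For $|V|>v_0$ it follows from Lemma \ref{direct}, because $1-M$ has compact support. By \eqref{mix}, $Q(Z_1-F_1)-\a Q[F_M]$ is acceptable. Hence so is $\fm(w)^2+\|w\|^2[F_M]$.

Finally, $F_M\gtrsim V^2\av F$, so \eqref{osc} gives $V^2G\les[F_M]+\Delta^{2/3}\delta^2$. We also have
\[
V^2q\les\|w\|^2+\delta^2+\|f\|^2+b^2/T^2 .
\]
To see this, apply Lemma \ref{lin}(1) to the last term of $|V|b\les a\les\|w\|+\|(1-\pi(D/2))\phi\|_1$ if $|V|\le\frac12$, and to the last term of $\|\phi\|\les\|w\|+\|\pi(10D)\phi\|$ otherwise. It follows that $V^4qG\les\|w\|^2[F_M]+\Delta^{2/3}\cD$.
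\end{proof}

We turn to the interaction between fast and slow waves. Define
\[
\cJ_j=\begin{cases}\cD&\text{if }|V|\ge\la_j/8,\\ b^2b_j^2&\text{if }|V|<\la_j/8.\end{cases}
\]
By Lemma \ref{lin}(1) and \eqref{bdd} we have $\cJ_j\les\cD$. Consequently $\cJ_j\les\cJ_{j+1}$.

\begin{prop}\label{B2}
The functions $\cJ_2$ and $\one_{\{|V|<\la_1/8\}}\cT_0$ are acceptable.
\end{prop}

\begin{proof}
Put
\[
\mathbf J_j=\iint\zeta\cJ_j,\qquad \mathbf I_j^{(i)}=\iint\zeta\,\|\pa_z^i\phi_{\le j+1}\|_1^2\,b_j^2\quad(i=0,1).
\]

\emph{Step 1.} We show that
\begin{equation}\label{s1}
\mathbf J_j\les\Delta+\mathbf I^{(0)}_{j+1}.
\end{equation}
Let $l=\|\phi_{\le j+2}\|_1$, and let the unit vector $\nu$ realize $\delta_w$. Then $\|\nu\cdot\pa\phi\|\les\delta_w+l$ and $b\les a+l$.

Suppose that $|V|\ge\la_j/8$. Then $\la_jb\le Ca\le C(\la_{j+1}b+b_{j+1})$ with absolute constants, so $b\les b_{j+1}\les a$. Therefore
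\[
b\delta\approx\fm(\phi)\les b\|\nu\cdot\pa\phi\|\les a\delta_w+l\,b_{j+1}.
\]
The other two terms of $\cD$ are acceptable here by Proposition \ref{B1}.

Suppose that $|V|<\la_j/8$. If $|\nu^0|\le\frac14\la_j|\nu^1|$, then Lemma \ref{lin}(1) applied to $w$ gives $b_j\les\delta_w+\|f\|+b/T$. Otherwise \eqref{V} gives $b\les\|\nu\cdot\pa\phi\|\les\delta_w+l$. In both cases
\[
bb_j\les a\delta_w+l\,b_{j+1}+b\|f\|+b^2/T .
\]
As $b^2\|f\|^2\les\Delta^{2/3}\cD$ by \eqref{bdd}, this proves \eqref{s1}.

\emph{Step 2.} Let $g=\pa_z^i\phi_{\le j+1}$ and $g_*=\phi_{>j}$. Their symbols have speeds at most $3\la_{j+1}$ and at least $\la_j/2$ respectively. Let $\sigma$ be the source $\sigma_{\pa_s}$ for $g$, and let $\sigma_*$ be the source $\sigma_{\pa_z}$ for $g_*$. Lemmas \ref{direct} and \ref{corr} give currents $\cC$ and $\cC_*$, supported in $\{|V|\le\la_j/20\}$ and $\{|V|\ge\la_j/4\}$ respectively, with
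\[
\av\sigma-\dv\cC=O(\cR),\qquad \av{\sigma_*}-\dv\cC_*=O(\cR).
\]
In particular $\mathbf S_j:=\iint\zeta|\av{\sigma_*}-\dv\cC_*|\les\Delta^{1/2}$. Define
\[
J=\big[\av{(\fe,\fp)(g)}+\cC\big],\qquad J_*=\big[\av{(\fp,\fs)(g_*)}-\cC_*\big].
\]
By \eqref{divcurl}, $\iint\zeta J\wedge J_*$ is $O(\Delta+\mathbf S_j)$ if $i=0$, and $O(\Delta^{3/2})$ if $i=1$.

For the weight $\varpi*\chi$ we have $\|g_z\|\le C\la_{j+1}\|g\|$ and $\la_j\|g_*\|\le C\|\pa_zg_*\|$ with absolute constants. By \eqref{es}, \eqref{locvir} and $R^{-1}\le\la_{j+1}$, the average of $\fs(g_*)$ is at least $c\la_j^2\|g_*\|_1^2-O(\|f\|^2)$. If $c_0$ is small, the part of $J\wedge J_*$ without corrections is thus bounded below by $\|g\|_1^2(c'b_j^2-C\|f\|^2)$ for some $c'>0$.

To estimate the errors, put
\[
\beta_1^2=\big[\one_{\{|V|\le\la_j/20\}}b^2\big],\qquad \beta_2^2=\big[\one_{\{|V|\ge\la_j/4\}}(q+\delta^2)\big].
\]
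Where $|V|\ge\la_j/4$ we have $b\les a\les\Delta^{1/2}$. Therefore
\[
[|\cC|]\les\Delta^{2/3}\beta_1^2,\qquad [|\cC_*|]\les\Delta\beta_2^2,\qquad \|f\|^2\les[b^{2p-2}q]\les[\cD]+\Delta\beta_2^2 .
\]
If $|V(X)|<\la_j/8$, then $\beta_2\les\delta$ by \eqref{osc}. If $|V(X)|\ge\la_j/8$, then \eqref{osc} and Lemma \ref{lin}(1) give $\beta_1\les\delta$, $\beta_2^2\les q+\delta^2$ and $\|g\|_1\les\delta+\|f\|+b/T$. In both cases
\[
(\|g\|_1^2+\beta_1^2)\beta_2^2\les\cD,\qquad \beta_1^2b_j^2\les\cJ_j .
\]
So the total error is $O(\|g\|_1^2[\cD]+\Delta\cD+\Delta^{2/3}\cJ_j)$. Here $\|g\|_1^2\les\Delta^{1/2}$ if $i=0$, and $\|g\|_1^2\les\Delta$ if $i=1$. We conclude that
\begin{equation}\label{s2}
\mathbf I_j^{(0)}\les\Delta+\mathbf S_j,\qquad \mathbf I_j^{(1)}\les\Delta^{3/2}+\Delta^{2/3}\mathbf J_j .
\end{equation}

\emph{Step 3.} By the Cauchy-Schwarz inequality, Propositions \ref{B0} and \ref{B1}, and \eqref{s2},
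\begin{equation}\label{s3}
\iint\zeta\,\one_{\{|V|<\la_{j+1}/8\}}\cT_j\les\Delta^{1/4}\big(\mathbf I^{(1)}_j\big)^{1/2}+\mathbf J_{j+1}+\Delta\les\Delta+\mathbf J_{j+1}.
\end{equation}
Where $|V|<\la_{j+1}/8$, the current $\cC_*$ vanishes. There we write $f(\phi)=f(\phi_{\le j+1})+\cO(b^{p-1}b_{j+1})$, and Lemma \ref{tail} gives $|\av{\sigma_*}|\les\ep\cT_j+b^{p+1}/T$. Elsewhere $\cR=\ep\cJ_{j+1}+b^{p+1}/T$. Hence $\mathbf S_j\les\Delta+\ep\mathbf J_{j+1}$. With \eqref{s1} and \eqref{s2} this gives
\[
\mathbf J_j\les\Delta+\ep\,\mathbf J_{j+2}.
\]
After $n_*$ iterations, $\mathbf J_2\les\Delta+\ep^{n_*}\Delta^{1/2}\les\Delta$. The claim for $\cT_0$ follows from \eqref{s3}.
\end{proof}

\subsection{Almost conservation of the particle number}\label{number}

We now estimate the term $\mu^2(f,\tilde\phi)$ in \eqref{H0}. We need a form of non-stationary phase in which no derivative falls twice on the same factor.

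\begin{lem}\label{nonstat}
Let $\eta=\cO_\infty(b)$ be vector valued, with spectrum in the ball of radius $1/5$. Let $1\le n\le4$, and suppose that $(\pa_s+\kappa_i\pa_z)\eta=\cO(B_i)$ and $|\kappa_i|\le1/10$ for $1\le i\le n$. Let $\Psi\in C^n$ satisfy $|\Psi^{(n)}(\eta)|\le N|\eta|^\sigma$ with $\sigma\ge0$. Then, for $|\Omega|\ge3/2$,
\[
|\av{e^{i\Omega s}\Psi(\eta)}|\les N|\Omega|^{-n}b^\sigma B_1\cdots B_n .
\]
\end{lem}

\begin{proof}
Let $\tilde\chi$ be a Schwartz function with spectrum in the ball of radius $4/5$. Then $e^{i\Omega s}\tilde\chi=(\pa_s+\kappa_i\pa_z)(e^{i\Omega s}\hat\chi)$, where $\hat\chi$ has the same spectrum and seminorms smaller by a factor $O(1/|\Omega|)$. Start from $\tilde\chi=\chi(X-\cdot)$ and integrate by parts. Absorb the factor $(\pa_s+\kappa_1\pa_z)\eta$, or its conjugate, into the test function. This factor and all its derivatives are $\cO_\infty(B_1)$, and it enlarges the spectrum by at most $1/5$. The step can therefore be carried out $n$ times.
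\end{proof}

\begin{prop}\label{N}
If $h$ has compact support, then
\[
\Big|\int_I\mu^2\int\av{f\tilde\phi}\,dzds\Big|\les\Delta^{1+c_*}.
\]
If $h\equiv1$, the same holds with the right side $\Delta^{1+c_*}+T\Delta^{1+\a}$.
\end{prop}

\begin{proof}
Call a term \emph{negligible} if its $L^1(I\times\R)$ norm is $O(\Delta^{1+c_*})$. By \eqref{small} and Proposition \ref{B0}, this is the case for $\ep$ times an acceptable function, and for
\[
b^{2p-4}\cD,\qquad b^pa/T,\qquad b^{2p}/T,\qquad b^{p+1}/T^2 .
\]
Let $\vartheta(V)$ vanish for $|V|\le\la_1/32$ and equal $1$ for $|V|\ge\la_1/16$.

\emph{Step 1: the support of $\vartheta$.} Here $\cD=\cJ_2$ and $b\les a$. So the integral of $b^{p+1}$ over this set is $O(\Delta^{1+\a})$ for each $s$. If $h\equiv1$, the trivial bound $|\av{f\tilde\phi}|\les b^{p+1}$ gives $O(T\Delta^{1+\a})$. If $h$ has compact support, Lemma \ref{corr}(1) and Proposition \ref{B2} give $O(\ep\Delta+\Delta^{1+\a})$.

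\emph{Step 2: removal of the high frequencies.} From now on $|V|\le\la_1/16$. We have $f\tilde\phi=\cG(\psi)$, where $\cG(\psi)=-f(\Re\psi)\Im\psi$. By Taylor's formula,
\[
\av{\cG(\psi)}=\av{\cG(\psi_{\le0})}+\av{\cG'(\psi_{\le1})\psi_{>0}}+O(b^{p-1}b_1^2).
\]
The last two terms are negligible by Lemma \ref{tail} and Proposition \ref{B2}.

\emph{Step 3: removal of the higher harmonics.} This step is a normal form in the sense of Shatah \cite{Sh}. Let $\Pi=\pi(20(\tau-1))$ and $\psi_*=\Pi\psi_{\le0}$. On the $\xi$-spectrum of $\psi_{\le0}$ we have $h=1$ and $|\om-1|\le1/40$. We freeze $\mu$ at $X$ in $\om$. Then \eqref{psi} reads
\[
(-i\pa_s-\om)\psi_{\le0}=\mu^2\om^{-1}f_{\le0}+\ell(s,D)\psi_{\le0}+\cO(b^p/T+b/T^2),
\]
where $\ell$ is affine in $s-s(X)$, with multipliers of size $O(1/T)$ as coefficients. In particular
\begin{equation}\label{shell}
(-i\pa_s-\om)\psi_{\le0}=\cO(d_0),\qquad d_0=b^p+b/T .
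\end{equation}
So the part of $\psi_{\le0}$ with $|\tau-1|\ge1/30$ is $\cO(d_0)$. Multiplication by $s$ does not enlarge the spectrum, whence $(1-\Pi)\ell\psi_{\le0}=\cO(d_0/T)$. It follows that
\[
\psi_{\le0}-\psi_*=Nf(\phi)+\cO(d_0/T),\qquad N=\frac{\mu^2(1-\Pi(\tau))\,\pi(\xi/\la_0)}{\om\,(\tau-\om)} .
\]
The symbol $N$ is real. Its kernel is integrable against every polynomial weight. Since $\phi-\Re\psi_*=\cO(d_0+b_0)$, we obtain
\begin{equation}\label{exp}
\av{\cG(\psi_{\le0})}=\av{\cG(\psi_*)}+\av{\cG'(\psi_*)Nf(\Re\psi_*)}+O\big(b^{p-1}(d_0^2+b_0^2)\big).
\end{equation}
The error is negligible, because $b^{3p-1}\les b^{2p-4}\cD$.

\emph{Step 4: the term of degree $2p$.} Expand in harmonics:
\[
f(\Re\psi_*)=\sum_{k\text{ odd}}c_kf_k,\qquad f_k=|\psi_*|^{p-k}\psi_*^k .
\]
Here $c_k=c_{-k}=O(|k|^{-p-1})$ are the Fourier coefficients of $f(\cos\theta)$. On real functions $N=N_e+iN_o$, where $N_e$ is real and symmetric, and $N_o$ is real and antisymmetric. Then
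\[
\cG'(\psi_*)Nf(\Re\psi_*)=\sum_{k,l}c_kc_l\,f_k\,(ikN_e-N_o)f_l .
\]
Among the terms with $k+l=0$, we pair $k$ with $-k$. By \eqref{transp}, their fast average is the divergence of a current of size $O(b^{2p})$, up to $O(b^{2p}/T)$. We integrate it by parts against $\mu^2(1-\vartheta(V))$. The boundary terms are $O(\Delta^{5/3})$. The term in which $\vartheta(V)$ is differentiated is $O(\ep\cJ_2)$.

For $k+l\ne0$, put $\eta=e^{-i\om_0s}\psi_*$, where $\om_0$ is the frequency of $\phi^\circ$. By \eqref{pw}, $\eta_s=\cO(d)$. Write $N_e$ and $N_o$ as convolutions. Apply Lemma \ref{nonstat} with $n=2$ and $\Omega=(k+l)\om_0$ to the pair formed by $\eta$ and a translate of $\eta$. The total is bounded by a constant times
\[
\sum_{k,l}|k|(|k|+|l|)^2|c_kc_l|\;b^{2p-2}d^2\les b^{2p-4}\cD .
\]
The series converges because $p>3$.

\emph{Step 5: the term of degree $p+1$.} Since $\cG(e^{i\theta})=\pa_\theta F(\cos\theta)$, we have
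\[
\cG(\psi_*)=\sum_{k\ne0\text{ even}}g_k|\psi_*|^{p+1-k}\psi_*^k,\qquad\sum|g_k|<\infty .
\]
Now put $\eta=e^{-i\mu(X)s}\psi_*$. By \eqref{wa}, $D\psi_*=\cO(a)$. With \eqref{shell} this gives $\eta_s=\cO(a+d_0)$. We claim that, for some $|\kappa|\le1/10$,
\begin{equation}\label{two}
(\pa_s+\kappa\pa_z)\eta=\cO(\delta_w+d_0).
\end{equation}
Let $\nu$ realize $\delta_w$. Up to $\cO(b/T)$, the function $D\psi_*$ is a compactly supported multiplier applied to $w$. So \eqref{shell} gives
\[
(\nu^0\om+\nu^1D)D\psi_*=\cO(\delta_w+d_0).
\]
If $|\nu^0|\ge1/10$, the first factor is elliptic for $|\xi|\le1/20$, and \eqref{two} holds with $\kappa=0$. Otherwise $\nu^0\om(\xi)+\nu^1\xi$ has a single zero $\xi_0$, which is simple and satisfies $|\xi_0|\le0.11$. We then choose $\kappa$ so that $\om(\xi)-\mu+\kappa\xi$ is divisible by $\xi(\xi-\xi_0)$. This proves \eqref{two}.

Each harmonic is of class $C^4$, with fourth derivatives $O(k^4|\eta|^{p-3})$. Apply Lemma \ref{nonstat} with $n=4$ and $\Omega=k\mu(X)$, using each of $\pa_s$ and $\pa_s+\kappa\pa_z$ twice. This yields
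\[
|\av{\cG(\psi_*)}|\les b^{p-3}(a+d_0)^2(\delta_w+d_0)^2\les\ep\big(a^2\delta_w^2+b^2\cD+b^4/T^2\big),
\]
which is negligible by Proposition \ref{B1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $Y_k(s)=\int|\psi|^{p+1-k}\psi^kdz$. By Lemma \ref{heat}(1) and \eqref{pow},
\[
Y_k'=ik\mu Y_k+O(\langle k\rangle\Delta^{4/3})\quad\text{on }I_3 .
\]
Let $\chi_0$ be any Schwartz function with spectrum in $[-\frac12,\frac12]$. One integration by parts shows that, on $I$ and uniformly in $k\ne0$,
\begin{equation}\label{Yk}
\chi_0*Y_k=O(\Delta^{4/3}).
\end{equation}
Take $\chi_0=\int\chi\,dz$. Convolve \eqref{H0} with $\chi_0$ and integrate over $I$. Expanding $F(\Re\psi)$ in harmonics, we get on $I$
\[
\chi_0*\Big(\mu\int F\,dz\Big)=U+O(\Delta^{4/3}),\qquad \chi_0*\cH_0=\cH+O(\Delta^{4/3}).
\]
By \eqref{vir} for $K^\flat$, the first term on the right of \eqref{H0} contributes
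\[
-\int_T^{T_1}(K^\flat+\a U)\frac{d\rho}\rho+O(\Delta^{4/3}).
\]
The last term contributes $O(T^{-2})$. For the remaining term we expand $\mu^2$ to first order and use \eqref{Yk} with $s\chi_0$ in place of $\chi_0$. This gives
\[
\chi_0*\big(\mu^2(f,\tilde\phi)\big)=\mu^2\int\av{f\tilde\phi}dz+O(\Delta^{4/3}/T).
\]
Proposition \ref{N} completes the proof.
\end{proof}

\subsection{Improving the bootstrap assumption}\label{improve}

\begin{prop}\label{decay}
For $h\equiv1$ we have
\[
\sup_{\rho\ge1}\rho\,\cH(\rho)+\int_1^\infty(K^\flat-K+U)\,d\rho\les1 .
\]
\end{prop}

\begin{proof}
Fix $\eta>0$ such that $(1-2\eta)(1+c_*)>1$ and $(1-2\eta)(1+\a)>2$. We have
\[
k^\flat-k=h-\langle\xi\rangle^{-1}-\xi\pa_\xi h .
\]
First take $h=\pi(\cdot/\Lambda)$, with $\Lambda$ so large that $k^\flat\ge(1-\eta)k$. By Lemma \ref{heat}(3), there is $T\les1$ for which $\Delta=2(\cH(T)+1/T)$ lies below any prescribed constant. As long as \eqref{BA} holds, Proposition \ref{key} gives
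\[
\cH(T_1)\le\tfrac12\Delta+C\Delta^{1+c_*}<\Delta .
\]
By continuity, \eqref{BA} holds up to $T'=e^{1/100}T$. On $[T,T']$ the function
\[
\hat\cH(\rho)=\cH(T)-\int_T^\rho(K^\flat+\a U)\frac{d\rho'}{\rho'}
\]
equals $\cH+O(\Delta^{1+c_*})$. Hence $\rho\pa_\rho\hat\cH\le-(1-\eta)\hat\cH+C\Delta^{1+c_*}$. If $\Delta$ is small, it follows that
\[
\cH(T')+1/T'\le(T/T')^{1-2\eta}\big(\cH(T)+1/T\big).
\]
By iteration, $\cH\les\rho^{-1+2\eta}$.

Now take $h\equiv1$. This changes $K$ by a bounded factor, and changes $\psi$ by $O(K^{1/2})$ in $H^1$. So the bound $\cH\les\rho^{-1+2\eta}$ persists. For large $T$ we apply Proposition \ref{key} with $\Delta=CT^{-1+2\eta}$. By the choice of $\eta$, we have $\hat\cH=\cH+O(T^{-1-c})$ on $[T,T']$ for some $c>0$. Therefore
\[
\pa_\rho(\rho\hat\cH)=-(K^\flat-K)-(\a-1)U+O(T^{-1-c}).
\]
Here $K^\flat\ge K$ and $\a>1$. We integrate over $[T,T']$ and sum over a geometric sequence of such intervals.
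\end{proof}

The region $\{t\ge0\}\setminus\{\rho\ge1\}$ is covered by $\Omega_1$ and its reflection. So Proposition \ref{decay} and Lemma \ref{ext}(1) give part (1) of Theorem \ref{main}.

\subsection{Scattering}

We return to the original coordinates and keep $h\equiv1$. Norms and scalar products are now taken in $y$, and $\om=(1-\rho^{-2}\pa_y^2)^{1/2}$.

\medskip

\emph{Convergence of the profile.} We adapt the argument of \cite{TY}. Put $A=e^{-i\rho}\rho^{1/2}\psi$ and $\mathcal K=(A,(\om-1)A)$. Then $U=c_p\rho^{-\a}\|A\|_{L^{p+1}}^{p+1}$ and $\mathcal K\les K^\flat-K+\rho^{-2}$. By \eqref{hyp} and Proposition \ref{decay},
\[
\|A\|_{L^2}\les1,\qquad\|A_y\|_{L^2}\les\rho^{1/2},\qquad U\les\rho^{-1},\qquad\int_1^\infty(\mathcal K+U)d\rho\les1 .
\]
Equation \eqref{psi} with $T=\rho$ gives
\[
A_\rho=i(\om-1)A+ie^{-i\rho}\rho^{-\a}\om^{-1}f(\Re(e^{i\rho}A))+O_{L^2}(\rho^{-3/2}),
\]
where the error includes $(1-\om^{-2})A/(2\rho)$. The operator $\om^{-1}$ is uniformly bounded on all $L^q$. Hence $|\pa_\rho\|A\|_{L^2}^2|\les U+\rho^{-3/2}$, and $\|A\|_{L^2}$ converges. For $\rho_1<\rho_2$ we have
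\begin{align*}
|(A(\rho_2)-A(\rho_1),A(\rho_1))|&\les\int_{\rho_1}^\infty\Big(\mathcal K^{\frac12}\frac{\rho_1^{1/2}}\rho+U^{\frac p{p+1}}\Big(\frac{\rho_1^{\a-1}}{\rho^\a}\Big)^{\frac1{p+1}}+\rho^{-\frac32}\Big)d\rho\\
&\les\Big(\int_{\rho_1}^\infty\mathcal K\Big)^{\frac12}+\Big(\int_{\rho_1}^\infty U\Big)^{\frac p{p+1}}+\rho_1^{-\frac12},
\end{align*}
which tends to zero as $\rho_1\to\infty$. So $A$ converges in $L^2$ to a limit $A_\infty$. Since $K\to0$, it follows that in $L^2$
\begin{equation}\label{asym}
\rho^{1/2}\phi=\Re(e^{i\rho}A_\infty)+o(1),\qquad \rho^{1/2}\phi_\rho=-\Im(e^{i\rho}A_\infty)+o(1),\qquad \rho^{-1/2}\phi_y=o(1).
\end{equation}

\medskip

\emph{The profile carries all the energy.} Let $\mathbf T$ be the energy momentum tensor of $\phi$, and let $e_0=\pa_\rho$, $e_1=\rho^{-1}\pa_y$. Thus $\pa_t=\cosh y\,e_0-\sinh y\,e_1$. Let $0\le\chi_Y(y)\le1$ equal $1$ for $|y|\le Y$ and $0$ for $|y|\ge Y+1$, with derivatives bounded uniformly in $Y$. Put
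\[
E_Y(\rho)=\int\chi_Y\,\mathbf T(\pa_t,e_0)\,\rho\,dy .
\]
Fix $\ell\ge1$ and let $\rho_Y=\ell e^Y$. The right endpoint of $\Sigma_{\rho_Y}\cap\{|y|\le Y\}$ is $(u,v)=(\ell,\ell e^{2Y})$. By the energy identity in the past of this arc and Lemma \ref{ext}(3),
\[
\liminf_{Y\to\infty}E_Y(\rho_Y)\ge E .
\]
On the other hand,
\[
\pa_\rho E_Y=-\int\chi_Y'\big(\cosh y\,\mathbf T_{01}-\sinh y\,\mathbf T_{11}\big)dy,\qquad
\mathbf T_{01}=\phi_\rho\,e_1\phi,\quad \mathbf T_{11}=(e_1\phi)^2+\a F+\tfrac14\Box\phi^2 .
\]
By part (1) of the theorem, $\int((e_1\phi)^2+F)dy\les\rho^{-2}$. The energy flux through $\Sigma_\rho$ is at most $E$. Together these give $\rho\int_{|y|\ge Y}\phi_\rho^2dy\les e^{-Y}$ for $\rho\ge\rho_Y$. So the terms other than $\Box\phi^2$ are $O(e^{Y/2}\rho^{-3/2}+e^Y\rho^{-2})$.

For the last term, let $m(\rho)=\int\chi_Y'\sinh y\,\phi^2dy$. By \eqref{hyp}, $|m|+|m_\rho|\les e^Y/\rho$. The term equals $\frac14(m_{\rho\rho}+m_\rho/\rho)+O(e^Y\rho^{-3})$. Integrating from $\rho_Y$, we find $|E_Y(\rho)-E_Y(\rho_Y)|\les\ell^{-1/2}$ for all $\rho\ge\rho_Y$. By \eqref{asym}, $E_Y(\rho)\to\frac12\int\chi_Y|A_\infty|^2\cosh y\,dy$ as $\rho\to\infty$. Letting $Y\to\infty$ and then $\ell\to\infty$, we conclude that
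\begin{equation}\label{noloss}
\int|A_\infty|^2\cosh y\,dy\ge2E .
\end{equation}

\medskip

\emph{Convergence in the energy space.} Let $g$ be a real free solution whose data have Fourier transforms in $C_c^\infty$. By stationary phase, $g$ satisfies \eqref{asym} with a profile $B\in C_c^\infty$, and
\[
\|(g,g_t)\|_{H^1\times L^2}^2=\int|B|^2\cosh y\,dy .
\]
Every $B\in C_c^\infty$ occurs in this way, and the profile of $g_t$ is $iB\cosh y$. Moreover $g\in L^{p+1}(\R^2)$, and $g$ decays rapidly outside a cone $|x|\le(1-c)|t|$.

The current $\phi\,\pa^\mu g-g\,\pa^\mu\phi$ has divergence $f(\phi)g$, which is integrable by part (1). Its fluxes through the slices $t=\mathrm{const}$ and through the hyperboloids therefore have the same limit:
\[
\lim_{t\to\infty}\int(\phi g_t-\phi_tg)\,dx=\lim_{\rho\to\infty}\int(\phi g_\rho-\phi_\rho g)\,\rho\,dy=\Im\int A_\infty\overline B\,dy .
\]
Let $S(t)$ be the free group. Such $g$ are dense, so the bounded family $S(-t)(\phi,\phi_t)(t)$ converges weakly in $H^1\times L^2$. Its limit is the data of a free solution $\phi^+$. Replacing $g$ by $g_t$, we see that the scalar product of $\phi^+$ and $g$ in $H^1\times L^2$ equals $\Re\int A_\infty\overline B\cosh y\,dy$. Taking the supremum over $B$ and using \eqref{noloss}, we get
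\[
\|(\phi^+,\phi_t^+)\|^2_{H^1\times L^2}\ge\int|A_\infty|^2\cosh y\,dy\ge2E\ge\|(\phi,\phi_t)(t)\|_{H^1\times L^2}^2\quad\text{for all }t .
\]
By weak lower semicontinuity, the norms converge and equality holds in \eqref{noloss}. The convergence is therefore strong. This proves parts (2) and (3) of Theorem \ref{main}.\qed

\end{document}
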